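\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bif}{\mathrm{bif}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\begin{document}
\title{On Bifurcation Currents of Rational Maps\\ and Complex Polynomial Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The space of monic and centered polynomial vector fields in $\C$ is divided into loci according to which separatrices are homoclinic. We prove that these loci describe the bifurcations of rational maps near parabolic parameters of arbitrary multiplicity. Take critical points attracted to different cycles of petals. In suitable holomorphic coordinates, the support of the product of their bifurcation currents is at bounded distance, in the period metric, from the locus where the corresponding separatrices are homoclinic. This determines the tangent cones of these supports. The lengths of the homoclinic separatrices give the mass of the bifurcation measure up to a bounded factor.\newline
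The appendix proves the underlying estimate: under any small perturbation of a parabolic point, orbits follow a separatrix for as long as it keeps a definite distance from infinity.
\end{abstract}

\section{Introduction}
Let $\Xi_d\simeq\C^{d-1}$ be the space of vector fields $\xi=P(z)\frac{d}{dz}$ with $P$ monic and centered of degree $d\ge2$. Their real-time flows were classified by Douady, Estrada and Sentenac \cite{DES} in the structurally stable case and by Branner and Dias \cite{BD} in general. Dias \cite{Di,Di2} studied the resulting decomposition of $\Xi_d$. A main motivation for this theory is parabolic implosion: near a multiple fixed point, iterating $z+P(z)$ resembles following the flow of $\xi$.

We prove that the resemblance holds between the parameter spaces. For example, magnify the space of polynomials $z+P(z)$ at $z+z^d$ by dilating the zeros of $P$. Then the support of the $k$-th power of the bifurcation current converges to the closure of the set of vector fields with simple zeros and at least $k$ homoclinic separatrices. The general result applies to every parabolic cycle of a rational map, and it needs the following definitions.

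\subsection{Zones and Analytic Data}
A vector field in $\Xi_d$ has $d-1$ separatrices outgoing from $\infty$ and $d-1$ incoming to $\infty$, labelled by their asymptotic directions. Each one either \emph{lands} at a zero of $P$ or is \emph{homoclinic}, meaning that it joins $\infty$ to itself. A \emph{class} consists of all vector fields with a given labelled separatrix graph.

Suppose that the zeros of $P$ are simple. The separatrices cut the plane into \emph{zones}. In the rectifying coordinate $\int dz/P$, a zone is either a horizontal strip running from a source to a sink, or a half-infinite cylinder around a center. Each strip has a distinguished transversal, which joins a copy of $\infty$ on its lower side to one on its upper side. The integral of $dz/P$ along it is a number $\alpha$ in the upper half-plane $\HH$, and $\Im\alpha$ is the height of the strip. The integral along a homoclinic separatrix is its \emph{length} $\tau>0$. These numbers are the \emph{analytic invariants}.

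\begin{theorem}[{\cite{BD}, \cite[Theorem 2.1]{Di}}]\label{classes}
There are finitely many classes. On a class with $n_1$ strips and $n_2$ homoclinic separatrices, the analytic invariants define a real analytic isomorphism onto $\HH^{n_1}\times\R_+^{n_2}$.
\end{theorem}

The \emph{period} of a simple zero $\zeta$ is $\tau_\zeta=2\pi\ii/P'(\zeta)$. For a set $S$ of zeros we put $\tau_S=\sum_{\zeta\in S}\tau_\zeta$. The sum over all zeros vanishes. The transversals and homoclinic separatrices cut the plane into pieces containing one zero each. Hence each period is an integer combination of the analytic invariants, with coefficients fixed on the class.

\subsection{Parabolic Cycles}
Let $(f_\lambda)$ be a holomorphic family of rational maps of degree $D\ge2$, with $\lambda$ near $0$ in a complex vector space. Suppose that $f_0$ has at least one parabolic cycle. We use \cite{Mi} for the standard theory.

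Consider one such cycle, of period $p$, whose multiplier $\varrho$ is a primitive $q$-th root of unity. Put $m=pq$. The points of the cycle are fixed points of $f_0^m$ of multiplicity $d=\nu q+1$, where $\nu$ is the number of cycles of attracting petals. To this cycle we associate
\[
\Xi_{d,q}=\{\xi\in\Xi_d: P(\varrho z)=\varrho P(z)\}\simeq\C^\nu .
\]
Let $\Xi$ be the product of these spaces over all parabolic cycles of $f_0$. We regard a point of $\Xi$ as a vector field on a disjoint union of planes. Let $\Xi^*$ be the dense open subset where all zeros are simple.

Let $\PP$ be the set of all cycles of attracting petals of $f_0$, so that $\#\PP=\dim\Xi$. The attracting directions of $z+z^d$ are the directions of the outgoing separatrices. Thus each $j\in\PP$ corresponds to an orbit of outgoing separatrices under $z\mapsto\varrho z$. We choose a separatrix $s_j$ in this orbit, and write $m_j$ for the corresponding $m$. For $I\subset\PP$ and $1\le k\le\#\PP$, put
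\[
H_I=\{\xi\in\Xi^*: s_j\text{ is homoclinic for all }j\in I\},\qquad H^k=\bigcup_{\#I=k}H_I .
\]
When $s_j$ is homoclinic, its length is denoted by $\tau_j(\xi)$.

\begin{definition}
The \emph{period metric} on $\Xi^*$ is the path metric with length element $\sum_\zeta|d\tau_\zeta|$. We write $\dist$ for its distance and $B(\xi,R)$ for its open balls.
\end{definition}

Proposition \ref{prep} in the appendix attaches to each $f_\lambda$ a vector field $\Pi(\lambda)\in\Xi$, whose zeros are the periodic points born from the parabolic points. The map $\Pi$ is holomorphic and $\Pi(0)=0$. We call the family \emph{versal} if $\Pi$ is a submersion at $0$. We then use local coordinates $\lambda=(\xi,\kappa)$ with $\xi=\Pi(\lambda)$. The family of all rational maps of degree $D$ and the family of all polynomials of degree $D$ are always versal (Proposition \ref{versal}).

\subsection{Bifurcation Currents}
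A \emph{marked point} is a holomorphic map $\lambda\mapsto c(\lambda)\in\hat\C$, for instance a simple critical point. Its bifurcation current $T_c$ is the limit of $D^{-n}$ times the pullback of the spherical area form, normalized to mass one, by $\lambda\mapsto f_\lambda^n(c(\lambda))$. We use the following facts \cite{DeM,BB,DF}.
\begin{itemize}
\item The local potentials converge uniformly. So $T_c$ has continuous potentials, products of such currents give no mass to proper analytic sets, and $T_c\wedge T_c=0$.
\item $T_c$ vanishes where the maps $\lambda\mapsto f^n_\lambda(c(\lambda))$ form a normal family.
\item In a local coordinate $z$ depending holomorphically on $\lambda$, there is a continuous plurisubharmonic Green function $\gamma(\lambda,z)$. If $f^n_\lambda(c(\lambda))$ has coordinate $Z(\lambda)$, then
\begin{equation}\label{green}
D^nT_c=dd^c\gamma(\lambda,Z(\lambda)).
\end{equation}
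The measure $dd^c\gamma(0,\cdot)$ is the measure of maximal entropy of $f_0$, whose support is the Julia set $J(f_0)$.
\item The sum $T_\bif$ of the currents of all critical points has the bifurcation locus as its support.
\end{itemize}
The supports of the products of these currents record where several critical points bifurcate independently. Our goal is the following theorem. It makes no assumption on the remaining critical points of $f_0$.

\begin{theorem}\label{main}
Let $(f_\lambda)$ be versal and let $I\subset\PP$ be non-empty. For $j\in I$, let $c_j$ be a marked point with $c_j(0)$ in the basin of the cycle of petals $j$. Put $T_I=\bigwedge_{j\in I}T_{c_j}$. For every sufficiently large $C$ there are a neighborhood $W$ of $0$ and a constant $A$ such that the following hold for all $\lambda=(\xi,\kappa)\in W$ with $\xi\in\Xi^*$.
\begin{itemize}
\item[i.] If none of the $c_j(\lambda)$ is attracted to an attracting cycle, and in particular if $\lambda\in\supp T_I$, then $\dist(\xi,H_I)<C$.
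\item[ii.] If $\xi\in H_I$, then $B(\xi,C)\times\{\kappa\}$ meets $\supp T_I$.
\item[iii.] If $I=\PP$ and $\xi\in H_\PP$, then the restriction of $T_\PP$ to $B(\xi,C)\times\{\kappa\}$ is a measure whose mass lies between $A^{-1}$ and $A$ times
\[
D^{-\sum_{j\in\PP}m_j\tau_j(\xi)} .
\]
\end{itemize}
\end{theorem}

The analytic invariants tend to infinity as $\xi\to0$, so a bounded error is very small on the natural scale. The constant $C$ does not deteriorate when $\xi$ approaches the vector fields with multiple zeros.

\begin{theorem}\label{biflocus}
Let $(f_\lambda)$ be versal, and suppose that every critical point of $f_0$ lies in an attracting or parabolic basin. There is $C$ such that, for $(\xi,\kappa)$ near $0$ with $\xi\in\Xi^*$:
\begin{itemize}
\item[i.] if $\dist(\xi,H^1)\ge C$, then $f_{(\xi,\kappa)}$ is hyperbolic;
\item[ii.] if $\xi\in H^1$, then $B(\xi,C)\times\{\kappa\}$ meets the bifurcation locus.
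\end{itemize}
Suppose moreover that each cycle of petals attracts exactly one critical point, counted with multiplicity. Then, for $1\le k\le\#\PP$:
\begin{itemize}
\item[iii.] if $(\xi,\kappa)\in\supp T_\bif^k$, then $\dist(\xi,H^k)<C$;
\item[iv.] if $\xi\in H^k$, then $B(\xi,C)\times\{\kappa\}$ meets $\supp T^k_\bif$.
\end{itemize}
\end{theorem}

The closest earlier work concerns the dynamical plane. Douady \cite{Do} described the discontinuity of Julia sets at parabolic maps, and McMullen \cite{Mc} gave conditions for their convergence. For multiple petals, Oudkerk \cite{Ou} followed orbits through the gates of a perturbation and applied this to sequences of Julia sets; see also Wang \cite{Wa}. Buff and Tan Lei \cite{BT} proved convergence for generic sequences, which they characterized by polynomial vector fields. Item i of Theorem \ref{biflocus} is a uniform statement in the same spirit. In parameter space, implosion has been used for cubic polynomials by Inou and Mukherjee \cite{IM}, who found parabolic parameters outside $\supp T_\bif^2$ at which both critical points are active, and by Zhang \cite{Zh}. To our knowledge, the supports of the higher currents and their masses near a parabolic point of arbitrary multiplicity had not been determined.

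\section{Metric Structure of the Loci}
This section concerns only vector fields. The letter $K$ denotes constants which may change from line to line. They never depend on $\xi$, on $\lambda$, or on the numbers $h$ and $M$ used below.

Put $|\xi|=\max_\zeta|\zeta|^{d-1}$, where $\zeta$ runs over the zeros in all factors, each with its own $d$. For $t>0$, let $\delta_t$ multiply the zeros by $t^{1/(d-1)}$. It preserves each class, multiplies $|\xi|$ by $t$, and divides all periods by $t$ \cite[Section 2.1]{Di}.

\subsection{Period Coordinates}
Label the zeros locally. The vector $(\tau_\zeta)$ then lies in the linear space defined in each factor by $\sum\tau_\zeta=0$ and $\tau_{\varrho\zeta}=\tau_\zeta$. This space has the same dimension as $\Xi$, and we give it the $\ell^1$ norm.

\begin{lemma}\label{metric}
On bounded subsets of $\Xi$, Euclidean length is at most a constant times period length. Given $R$, if $\xi\in\Xi^*$ is close enough to $0$, then $B(\xi,R)$ is relatively compact in $\Xi^*$ and contained in $\{|\xi'|\le2|\xi|\}$. Moreover, the local inverse of the period map at $\xi$ extends holomorphically to the ball of radius $R$, and maps it onto $B(\xi,R)$.
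\end{lemma}
\begin{proof}
Write $1/P=\sum r_\zeta/(z-\zeta)$, so that $\tau_\zeta=2\pi\ii r_\zeta$, and differentiate along a path. This gives
\[
-\dot P=YP+XP'-X'P,\qquad X=P\sum\frac{r_\zeta\dot\zeta}{z-\zeta},\quad Y=P\sum\frac{\dot r_\zeta}{z-\zeta}.
\]
Here $\deg X\le d-1$, while $\deg Y$ and $\deg\dot P$ are at most $d-2$. For $X=z^k$, the leading term of $XP'-X'P$ is $(d-k)z^{d+k-1}$. The coefficients of $z^{2d-2},\dots,z^{d-1}$ therefore give a triangular system for $X$ with constant non-zero diagonal. So $X$, and hence $\dot P$, is linear in $Y$ with coefficients polynomial in $P$. On bounded sets, $\|Y\|\le K\sum|\dot r_\zeta|$. This proves the first statement. It also shows that the period map is an immersion, hence locally biholomorphic.

Apply $\delta_{1/|\xi|}$. The ball becomes a ball of radius $R|\xi|$ about a point with $|\cdot|=1$, and so it has small Euclidean diameter. This gives the inclusion. The periods are bounded on the ball, so the $|P'(\zeta)|$ are bounded below, which gives relative compactness. Paths of length less than $R$ in period space can therefore be lifted. Lifting radii gives the extension, and uniqueness of lifts identifies its image.
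\end{proof}

\subsection{Free Rectangles}
The metric $|dz|/|P|$ is complete on the sphere minus the zeros of $P$. It is flat, with a cone point of angle $2\pi(d-1)$ at $\infty$. Let $r(z)$ be the flat distance from $z$ to $\infty$. There is $c_0>0$ such that, with
\[
\sigma=c_0/|\xi|,
\]
the set $\{r<\sigma\}$ is a Euclidean cone. By scaling it suffices to see this for $|\xi|\le1$, where it follows from the local form of $\int dz/P$ at $\infty$. We also have
\begin{equation}\label{small}
|z|^{d-1}\le K/h\quad\text{and}\quad|P'(z)|\le K/h\qquad\text{if }r(z)\ge h/2\text{ and }h\le\sigma .
\end{equation}
Indeed, if $|z|\ge2\max|\zeta|$, a radial path gives $r(z)\le K|z|^{1-d}$. Otherwise $|z|^{d-1}\le K|\xi|$.

For an outgoing separatrix $s$, let $\Psi_s$ be the solution of $\Psi'=P(\Psi)$ which has $\Psi_s(0)=\infty$ and parametrizes $s$ for $w>0$. It is defined on the half-disk $\{0<|w|<\sigma,\ \Re w\ge0\}$, is univalent in its interior, and depends holomorphically on $\xi$. For an incoming separatrix we define $\Psi_s$ in the same way on the left half-disk.

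\begin{definition}
Let $s$ be outgoing and $0<L\le\infty$. The rectangle
\[
\mathcal R(L,h)=\{0<\Re w<L,\ |\Im w|<h\}
\]
is \emph{free} for $s$ if $\Psi_s$ extends to it holomorphically with values in $\C$. We denote by $V_s(\xi)$ the set of $v$ with $\Re v>0$ such that $\Psi_s$ continues along the open segment $(0,v)$ with finite values and tends to $\infty$ at $v$.
\end{definition}

Along a bounded segment, a solution either continues or tends to $\infty$. Since the rectangle is star-shaped about $0$, it is free exactly when it misses $V_s(\xi)$. The separatrix $s$ is homoclinic exactly when $V_s(\xi)$ meets $\R$.

For $v\in V_s(\xi)$, the image of $[0,v]$ is a homoclinic separatrix of a rotated vector field, and hence a Jordan curve. Therefore $|v|\ge\sigma$, and for $\xi\in\Xi^*$ the residue theorem gives $v=\tau_S$ for some $S$. Near the end of the segment we have
\begin{equation}\label{end}
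\Psi_s(w)=\Psi_{s'}(w-v)
\end{equation}
for an incoming separatrix $s'$. If $\mathcal R(\Re v,h)$ is free and $|\Im v|<h$, then \eqref{end} holds at all points of this rectangle with $|w-v|<\sigma$.

\begin{lemma}\label{limits}
Let $\xi_n\to\xi$ in $\Xi^*$.
\begin{itemize}
\item[i.] If $v=\tau_S(\xi)\in V_s(\xi)$, with $S$ as above, then $\tau_S(\xi_n)\in V_s(\xi_n)$ for large $n$, with the same $s'$.
\item[ii.] If $v_n\in V_s(\xi_n)$ and $v_n\to v$ with $\Re v>0$, then $V_s(\xi)$ meets $(0,v]$.
\end{itemize}
\end{lemma}
\begin{proof}
For i, follow $\Psi_s$ to a point of $(0,v)$ close to $v$. Solutions depend continuously on parameters, so for $\xi_n$ we also arrive in the image of $\Psi_{s'}$. Hence \eqref{end} holds for $\xi_n$ with some $v_n\to v$, and the new curve surrounds the same zeros. For ii, if $\Psi_s$ stayed finite along $(0,v]$ for $\xi$, it would stay finite along $(0,v_n]$ for $\xi_n$.
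\end{proof}

\begin{lemma}\label{inj}
If $\mathcal R(L,h)$ is free and $h<\sigma$, then $\Psi_s$ is injective on $\mathcal R(L,h/2)$.
\end{lemma}
\begin{proof}
Suppose that $\Psi_s(w_1)=\Psi_s(w_1+b)$, with both points in $\mathcal R(L,h/2)$, $b\ne0$ and $\Re b\ge0$. By uniqueness of solutions, $\Psi_s(w)=\Psi_s(w+b)$ on the convex set where $w$ and $w+b$ lie in $\mathcal R(L,h)$. Let $w\to0$ in this set. The left side tends to $\infty$. The right side stays finite, because $b$ lies in $\mathcal R(L,h)$ or in the initial half-disk.
\end{proof}

\subsection{Forming and Breaking Homoclinic Separatrices}
The rotation $z\mapsto\varrho z$ permutes the strips and homoclinic separatrices of a vector field in $\Xi_{d,q}$. Change its analytic invariants in a way which respects this permutation. The new vector field and its rotated copy have the same class and invariants, so they coincide by Theorem \ref{classes}. All the deformations below are of this kind, and hence stay in $\Xi$.

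\begin{proposition}\label{closing}
Let $h\ge1$, and let $\xi\in\Xi^*$ be close enough to $0$, depending on $h$. If $\mathcal R(\infty,h)$ is free for none of the $s_j$ with $j\in I$, then $\dist(\xi,H_I)\le Kh$.
\end{proposition}
\begin{proof}
The hypothesis is open by Lemma \ref{limits}. Multiplying the zeros by $e^{\ii\theta}$ rotates the periods. After an arbitrarily small such change, no non-zero $\tau_S$ is real, and there is no homoclinic separatrix.

Each $s_j$ now lands at a sink. As in the appendix of \cite{Di}, lay out the strips around this sink one above the other, repeating them periodically. The copies of $\infty$ form a sequence $(v_k)_{k\in\mathbb Z}$ with $v_0=0$, where $v_{k+1}-v_k$ is the invariant of the $k$-th strip. The map $\Psi_{s_j}$ extends to the complement of the half-lines $v_k+(-\infty,0]$, and tends to $\infty$ at each $v_k$.

For $j\in I$, the hypothesis gives $k$ with $\Re v_k>0$ and $|\Im v_k|<h$. Choose $|k|$ minimal. The points $v_l$ with $l$ strictly between $0$ and $k$ have $\Re v_l\le0$, so $v_k\in V_{s_j}(\xi)$. All the strips between $v_0$ and $v_k$ have height less than $h$.

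For $0<t\le1$, replace every invariant $\alpha$ with $\Im\alpha<h$ by $\Re\alpha+\ii t\Im\alpha$. This gives a path in the class, of period length at most $Kh$. By Lemma \ref{metric}, it converges to some $\xi'\in\Xi^*$ as $t\to0$. Along the path the real parts of the $v_l$ do not change. So $v_k$ stays in $V_{s_j}$, and it tends to a positive real number. By Lemma \ref{limits}, $s_j$ is homoclinic for $\xi'$. This holds for all $j\in I$ simultaneously, so $\xi'\in H_I$.
\end{proof}

\begin{proposition}\label{opening}
There is $c\in(0,1/8]$ with the following property. Let $M$ be large, and put $\Delta=\{u\in\C^I:|u_j|<cM\}$. Let $\xi\in H_I$ be close enough to $0$, depending on $M$. Then there are an integer $h\in[M/2,M]$ and a holomorphic immersion $u\mapsto\xi(u)$ of $\Delta$ into $B(\xi,KM)$ such that, for $j\in I$ and $u\in\Delta$,
\[
v_j:=\tau_j(\xi)+u_j\in V_{s_j}(\xi(u))\qquad\text{and}\qquad\mathcal R(\Re v_j,h)\text{ is free for }s_j .
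\]
If $I=\PP$, this immersion is the inverse of the period map at $\xi$, in linear coordinates.
\end{proposition}
\begin{proof}
Add $\ii M$ to the invariant of every strip, and keep the homoclinic lengths fixed. We obtain $\xi_1\in H_I$ with $\dist(\xi,\xi_1)\le KM$. If $I=\PP$, there are no strips and $\xi_1=\xi$. Every zone of $\xi_1$ has height greater than $M$, so $\mathcal R(\tau_j,M)$ is free for $s_j$.

Let $n_0$ be the number of sets $S$, and put $R=M/(8n_0)$. For large $M$, some integer $h\in[M/2,M]$ differs by more than $R$ from every $|\Im\tau_S(\xi_1)|$. Parametrize vector fields by the ball of radius $R$ in period space about $\xi_1$, using Lemma \ref{metric}. On this ball, no $|\Im\tau_S|$ equals $h$. The length $\tau_j$ extends to a linear function $v_j=\tau_{S_j}$, with $|\Im v_j|<h$. We may assume that $h\le\sigma/10$ throughout.

Consider the subset of the ball where $v_j\in V_{s_j}$ and $\mathcal R(\Re v_j,h)$ is free. It contains the center. It is closed: freeness passes to limits by Lemma \ref{limits}.i, and then $v_j\in V_{s_j}$ passes to limits by Lemma \ref{limits}.ii.

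It is also open. The condition $v_j\in V_{s_j}$ is open by Lemma \ref{limits}.i. Since no element of $V_{s_j}$ has imaginary part $\pm h$, the map $\Psi_{s_j}$ is finite on
\[
\{0\le\Re w\le\Re v_j-h,\ |\Im w|\le h\}\setminus\{0\}.
\]
This remains true for nearby vector fields, and \eqref{end} extends $\Psi_{s_j}$ to the rest of the rectangle. So the subset is the whole ball.

The functions $v_j$, $j\in I$, are linearly independent, because the lengths $\tau_j$ can be varied independently by Theorem \ref{classes}. Only finitely many such systems of linear functions occur, so they have right inverses of bounded norm. A right inverse gives the required immersion, with $c$ depending only on $\Xi$.
\end{proof}

\section{Stability and Bifurcations of Rational Maps}
Near one point of each parabolic cycle we use the coordinate $z$ of Proposition \ref{prep}, and we write $F_\lambda=f_\lambda^m$. The maps $\Psi_s$ refer to the vector field $\Pi(\lambda)$.

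\subsection{Versal Families}
The proof below is an instance of Epstein's approach to transversality. We use the following special case of the injectivity theorem in \cite[Sections 2 and 3]{Ep}. Let $f$ be a rational map of degree at least two with a parabolic cycle. Let $Q$ be a meromorphic quadratic differential with $f_*Q=Q$. If every multiple pole of $Q$ is a parabolic periodic point, and has order less than twice the multiplicity $d$ of that point, then $Q=0$.

\begin{proposition}\label{versal}
The family of all rational maps of degree $D$, and the family of all polynomials of degree $D$, are versal at each of their members having a parabolic cycle.
\end{proposition}
\begin{proof}
Write $f=f_0$. If $d\Pi$ is not onto, a non-zero linear functional annihilates its image. On the factor $\Xi_{d,q}$, this functional has the form $\dot P\mapsto\Res_0(Q_0\cdot\dot P\frac d{dz})$, where
\[
Q_0=\sum b_kz^{-k-1}dz^2,\qquad 0\le k\le d-2,\quad k\equiv1\pmod q .
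\]
Since $f^p(z)=\varrho z+O(z^d)$, the differential $(f^p)^*Q_0-Q_0$ is holomorphic. Transporting $Q_0$ by $f$ therefore gives an invariant system of principal parts $Q_x$ at the points $x$ of the cycle.

By Proposition \ref{prep}, $\dot P\equiv\dot F\equiv\dot F/F_0'$ modulo $z^{d-1}$. Let $v$ be the meromorphic vector field $(Df)^{-1}\dot f$. The chain rule gives $(\dot F/F_0')\frac d{dz}=\sum_{k<m}(f^k)^*v$. After absorbing the factors $q$ into the $Q_x$, we obtain
\begin{equation}\label{residues}
\sum_x\Res_x(Q_x\cdot v)=0
\end{equation}
for every $\dot f$, where $x$ runs over all parabolic periodic points.

For rational maps, $v$ ranges over all vector fields with poles bounded by the critical divisor of $f$. By Serre duality, \eqref{residues} says that there is a global quadratic differential $Q$ which has the principal parts $Q_x$, has no other poles, and vanishes on the critical divisor. A point of local degree $e$ at which $Q$ has order at least $e-1$ contributes to $f_*Q$ a term of order at least $(e+1)/e-2>-1$, that is, a holomorphic term. Hence $f_*Q-Q$ is holomorphic on the sphere, and so it vanishes.

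For polynomials, $v$ ranges over the vector fields which vanish at $\infty$ and have poles bounded by the finite critical divisor. The same argument gives $Q$, now with at most a simple pole at $\infty$ in addition. Then $f_*Q-Q$ has at most one simple pole, so again it vanishes.

In both cases Epstein's theorem gives $Q=0$, a contradiction.
\end{proof}

\subsection{Passive Points}
For $\lambda=0$ we have $P=z^d$, and $\Psi_s^{-1}(z)=-z^{1-d}/(d-1)$. In this coordinate, $F_0$ has the form $w\mapsto w+1+o(1)$. Let $x$ lie in the basin of $j\in\PP$. Then there are a closed disk $X$ about $x$ and an integer $k$ such that $f_0^{k+m_jn}=\Psi_{s_j}(n+o(n))$ uniformly on $X$. By continuity, given $\epsilon\in(0,1/8)$, for every large integer $h$ there is a neighborhood of $\lambda=0$ on which
\begin{equation}\label{entry}
f_\lambda^{k+m_jh}(X)\subset\Psi_{s_j}(\{|w-h|<\epsilon h\}).
\end{equation}

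\begin{lemma}\label{passive}
Let $X$ be a compact subset of the basin of $j\in\PP$. For every large integer $h$, the following holds for $\lambda$ near $0$. If $\Pi(\lambda)\in\Xi^*$ and $\mathcal R(\infty,h)$ is free for $s_j$, then $X$ is attracted to an attracting cycle of $f_\lambda$.
\end{lemma}
\begin{proof}
The separatrix $s_j$ lands at a sink $\zeta$. Cover $X$ by finitely many disks satisfying \eqref{entry}, and apply Theorem \ref{tracking} with $L=\infty$. In the notation of that theorem $r_n\to\infty$, and the $n$-th iterate is within flat distance $r_n/4$ of $\Psi_{s_j}(h+n)$. It is thus joined to this point by a path on which $r\ge3r_n/4$. So the orbit under $F_\lambda$ tends to $\zeta$.

It remains to see that $\zeta$ attracts for $F_\lambda$. Near $\zeta$, the flow for complex time $\tau_\zeta$ is the identity. Lemma \ref{inj} therefore gives $|\Im\tau_\zeta|\ge h/2$. As $\zeta$ is a sink, this means $\Re(1/P'(\zeta))\le-h/(4\pi)$. Letting $z\to\zeta$ in \eqref{normal} gives
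\[
\frac1{\log F_\lambda'(\zeta)}=\frac1{P'(\zeta)}+a(\lambda).
\]
The function $a$ is bounded, so the real part is negative for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.i]
Apply Lemma \ref{passive} to small closed disks about the points $c_j(0)$, with a common $h$. If no $c_j(\lambda)$ is attracted to an attracting cycle, then $\mathcal R(\infty,h)$ is free for none of the $s_j$, $j\in I$. Proposition \ref{closing} gives $\dist(\xi,H_I)\le Kh$. Finally, if some $c_j(\lambda)$ is attracted to an attracting cycle, then $T_{c_j}$, and hence $T_I$, vanishes near $\lambda$.
\end{proof}

\subsection{Independent Bifurcations}
The Julia set $J(f_0)$ meets every repelling petal. Taking backward iterates inside the petal, we find for every incoming separatrix $s'$ points
\begin{equation}\label{exit}
\Psi_{s'}(-n+o(n))\in J(f_0),\qquad n\to\infty,
\end{equation}
where $\Psi_{s'}$ refers to $\lambda=0$. We will send the marked orbits to these points independently. The idea of then comparing $T_I$ with a product of measures of maximal entropy goes back to Buff and Epstein \cite{BE}, who used it at postcritically finite maps.

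\begin{proof}[Proof of Theorem \ref{main}.ii and iii]
Fix a large $M$. Below, $o(M)$ denotes a quantity whose ratio to $M$ is as small as we wish, provided that $M$ is large and $(\xi,\kappa)$ is then close enough to $0$. Let $\xi\in H_I$, take $h$ and $\xi(u)$ from Proposition \ref{opening}, and put $\lambda(u)=(\xi(u),\kappa)$. By Lemma \ref{metric}, $\lambda(u)\to0$ uniformly on $\Delta$ as $(\xi,\kappa)\to0$.

By \eqref{entry}, the iterate of $c_j(\lambda(u))$ of order $k_j+m_jh$ is $\Psi_{s_j}(w_0)$, with $w_0=h+o(M)$. Let $n$ be the integer, independent of $u$, such that
\[
\tau_j(\xi)-2h-1<h+n\le\tau_j(\xi)-2h .
\]
Apply Theorem \ref{tracking} with $L=\Re v_j$. By \eqref{end} we have $r_n\le|h+n-v_j|\le3h$. Hence $|w_n-w_0-n|\le K$. Using \eqref{end} again, we get
\begin{equation}\label{passage}
f_{\lambda(u)}^{N_j}\bigl(c_j(\lambda(u))\bigr)=\Psi_{s_j'}\bigl(-2h-u_j+e_j(u)\bigr),\qquad\sup_\Delta|e_j|=o(M),
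\end{equation}
where $N_j=k_j+m_j(h+n)$. The function $e_j$ is holomorphic, since $\Psi_{s_j'}$ is univalent and depends holomorphically on $u$. For fixed $M$, the difference $N_j-m_j\tau_j(\xi)$ is bounded.

Let $\mu$ be the pullback of $D^{\sum N_j}T_I$ by $u\mapsto\lambda(u)$. We claim that $\mu(\frac12\Delta)$ is bounded above and below by positive constants when $(\xi,\kappa)$ is close to $0$.

It suffices to consider a sequence $(\xi,\kappa)\to0$. After passing to a subsequence, $h$ and the $s_j'$ are constant, and $e=(e_j)$ converges locally uniformly to a map $e^\infty$. By \eqref{green} and \eqref{passage}, the potentials of the pullbacks of $D^{N_j}T_{c_j}$ converge locally uniformly to
\[
\gamma\bigl(0,\Psi_{s_j'}(-2h-\chi_j(u))\bigr),\qquad\chi=\mathrm{id}-e^\infty .
\]
For large $M$, Cauchy's estimates give $\|De^\infty\|\le1/2$ on $\frac34\Delta$, in the maximum norm. So $\chi$ is biholomorphic from $\frac34\Delta$ onto its image, and $\chi(\frac12\Delta)\supset\frac14\Delta$.

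Products of currents are continuous under locally uniform convergence of plurisubharmonic potentials. Hence $\mu$ converges weakly on $\frac34\Delta$ to $\chi^*(\bigotimes_j\mu_j)$, where $\mu_j$ is the measure of maximal entropy of $f_0$ read in the chart $x\mapsto\Psi_{s_j'}(-2h-x)$. By \eqref{exit} with $n=2h$, each $\mu_j$ charges the disk $|x|<cM/4$. The limit measure is therefore positive on $\frac12\Delta$ and finite on its closure. This proves the claim.

In particular, $T_I$ has non-zero restriction to the immersed polydisk. This forces $\supp T_I$ to meet it. Indeed, where $T_I$ vanishes, its restrictions to almost all parallel submanifolds vanish, and then all of them vanish by continuity of the potentials. This proves ii for every $C\ge KM$.

Now let $I=\PP$. Then $u$ is a full system of period coordinates centered at $\xi$. The map $u\mapsto\xi(u)$ has bounded multiplicity, because a vector field determines its periods up to order. The claim thus gives the lower bound in iii. For the upper bound, apply the claim with a larger $M$, chosen so that the image of $\frac12\Delta$ contains $B(\xi,C)$.
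\end{proof}

\begin{proof}[Proof of Theorem \ref{biflocus}]
Critical points in attracting basins of $f_0$ remain in attracting basins. Apply Lemma \ref{passive} to small closed disks about the other critical points. If $\dist(\xi,H^1)>Kh$, then $\mathcal R(\infty,h)$ is free for every $s_j$, by Proposition \ref{closing}. So all critical points are attracted to attracting cycles. This proves i.

For ii, let $\xi\in H_{\{j\}}$. The basin of $j$ contains a critical point of $f_0$. It may be multiple, and so split into several critical points of $f_\lambda$. Each of them satisfies the estimate \eqref{passage} with $I=\{j\}$. Repelling periodic points are dense in $J(f_0)$, so we may take the points in \eqref{exit} to be preimages of one. The point with $n=2h$ then has a holomorphic continuation $y(\lambda)$ which is eventually mapped to a repelling cycle. Consider the product
\[
\prod_c\Bigl(\Psi_{s_j'}^{-1}\bigl(f^{N_j}_{\lambda(u)}(c)\bigr)-\Psi_{s'_j}^{-1}\bigl(y(\lambda(u))\bigr)\Bigr)
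\]
over these critical points, with multiplicity. It is holomorphic in $u$, and each factor is $-u+o(M)$. By Rouch\'e's theorem it has an isolated zero in $\frac12\Delta$. There a critical point is mapped to a repelling cycle, and this relation does not persist. Such a parameter lies in the bifurcation locus.

Under the additional hypothesis, the critical points $c_j$, $j\in\PP$, are simple and can be marked. Near $0$ we have $T_\bif=\sum_jT_{c_j}$, and so $T_\bif^k=k!\sum_{\#I=k}T_I$. Items iii and iv now follow from Theorem \ref{main}.
\end{proof}

\subsection{Tangent Cones and Density of Hyperbolic Maps}
Let $(\Sigma,H)$ be one of the pairs $(\supp T_I,H_I)$, $(\supp T_\bif,H^1)$ or $(\supp T^k_\bif,H^k)$, under the corresponding hypotheses above. Put $\Sigma_\kappa=\{\xi:(\xi,\kappa)\in\Sigma\}$.

\begin{corollary}\label{cones}
As $t\to0$, the sets $\delta_t^{-1}\Sigma_\kappa$ converge to $\overline H$. More precisely, on each compact subset of $\Xi$, every point of either set is within Euclidean distance $O(t)$ of the other set, uniformly for small $\kappa$.
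\end{corollary}
\begin{proof}
The map $\delta_t^{-1}$ preserves $H$, and it turns a path of period length less than $C$ into one of period length less than $Ct$. By Lemma \ref{metric}, the statement follows for points of $H$, and for points of $\delta_t^{-1}\Sigma_\kappa$ with simple zeros. Our currents give no mass to the analytic set $\{\xi\notin\Xi^*\}$, so parameters with simple zeros are dense in $\Sigma$. The estimates are uniform in $\kappa$, and so they pass to the closures.
\end{proof}

Aspenberg \cite{As} showed that Misiurewicz maps with non-empty Fatou set are Lebesgue density points of hyperbolic maps. His result excludes parabolic cycles. The next corollary treats the parabolic case, and quantifies the generic convergence found in \cite{BT}.

\begin{corollary}\label{density}
Let $(f_\lambda)$ be versal. Each of the following sets occupies a proportion $O(\sqrt\epsilon)$ of the ball $\|\lambda\|<\epsilon$:
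\begin{itemize}
\item[i.] the non-hyperbolic maps, if every critical point of $f_0$ lies in an attracting or parabolic basin;
\item[ii.] the maps whose Julia set is at Hausdorff distance more than a given $\eta>0$ from $J(f_0)$, if $f_0$ has no Siegel disk or Herman ring.
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma \ref{passive}, there is $h$ with the following property. For each $\lambda$ near $0$ in the set considered, either $\xi\notin\Xi^*$, or $\mathcal R(\infty,h)$ fails to be free for some $s_j$. For ii, we apply the lemma to the points of parabolic basins at distance at least $\eta$ from $J(f_0)$. We also use the persistence of attracting basins and the lower semicontinuity of Julia sets.

The first alternative has measure zero. In the second, some $S$ satisfies $|\tau_S|\ge\sigma$ and $|\Im\tau_S|<h$. Multiplying the zeros by $e^{\ii\theta}$ acts unitarily on the coefficients, and multiplies the periods by $e^{-\ii(d-1)\theta}$. On each orbit of this action, the second alternative therefore has proportion at most $Kh/\sigma\le Kh|\xi|$. If the coefficients are $O(\epsilon)$, the zeros are $O(\epsilon^{1/d})$, and so $|\xi|=O(\sqrt\epsilon)$. Integrating over the orbits finishes the proof.
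\end{proof}

\section{Polynomials Near $z+z^d$}
Consider the family $f_\xi(z)=z+P(z)$, parametrized by $\xi\in\Xi_d$ itself. Here $D=d$ and all $m_j=1$. By Proposition \ref{prep}, the derivative of $\Pi$ at $0$ is the identity, so the family is versal. The map $z+z^d$ has $d-1$ petals and $d-1$ simple finite critical points. Each petal therefore attracts exactly one, and all of Theorem \ref{biflocus} applies.

The change of parameter $\Pi$ disappears in the limit. The zeros of $\Pi(\xi)$ are the images of the zeros of $\xi$ under a change of coordinate whose derivative tends to $1$ as $(\xi,z)\to0$. Both sets of zeros are centered. It follows that $\delta_t^{-1}\circ\Pi\circ\delta_t\to\mathrm{id}$ locally uniformly. So Corollary \ref{cones} gives, in the original coefficients,
\[
\delta_t^{-1}\bigl(\supp T_\bif^k\bigr)\longrightarrow\overline{H^k}\qquad(t\to0,\quad1\le k\le d-1).
\]

For $k=1$, the complement of the limit is the set of structurally stable vector fields. For $k=d-1$, the support of the bifurcation measure $\mu_\bif=T_\bif^{d-1}$ is the Shilov boundary of the connectedness locus \cite{DF}. Its tangent cone at $z+z^d$ is thus the closure of the set of vector fields all of whose zeros are centers.

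For $d=2$, take $P=z^2+\epsilon$ with $\epsilon>0$. The homoclinic separatrix is the real line, of length $\pi/\sqrt\epsilon$. Theorem \ref{main}.iii then recovers the familiar exponential rate $2^{-\pi/\sqrt\epsilon}$ for harmonic measure near the cusp of the Mandelbrot set.

\appendix
\section{Appendix: Orbits Follow Separatrices}
We work near one point of a parabolic cycle, and put $g_\lambda=f^p_\lambda$ and $F_\lambda=g_\lambda^q$. The family need not be versal.

\subsection{Preparation of Forms}
The following preparation is related to Kostov's theorem \cite{Ko} and to the approximate normal forms used by Rib\'on \cite{Ri}. We place the formal invariant in a term $a\log P$. It then changes the periods only by a bounded amount, even when zeros are about to collide.

\begin{proposition}\label{prep}
For $\lambda$ near $0$ there are a coordinate $z$ on a fixed disk $U$, a vector field $P_\lambda\frac d{dz}\in\Xi_{d,q}$ with $P_0=z^d$, and bounded functions $a(\lambda)$ and $b(\lambda,z)$, all holomorphic in $\lambda$ and $z$, with the following properties. The quotient $(F_\lambda(z)-z)/P_\lambda(z)$ is holomorphic and equals $1$ at $(\lambda,z)=0$. With $G=a\log P_\lambda+b$,
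\begin{equation}\label{normal}
\int_z^{F_\lambda(z)}\Bigl(\frac{dz}{P_\lambda}+dG\Bigr)=1+O(|P_\lambda(z)|^3)
\end{equation}
uniformly, the integral being taken along the segment. Moreover, $g_0(z)=\varrho z+O(z^d)$, and the derivatives with respect to $\lambda$ at $0$, in the coordinate for $\lambda=0$, satisfy $\dot P\equiv\dot F$ modulo $z^{d-1}$.
\end{proposition}

The map $\Pi$ of the introduction collects these vector fields over all parabolic cycles.

\begin{proof}
We work with holomorphic germs in $(\lambda,y)$, where $y$ is a coordinate with $F_0(y)=y+y^d+\cdots$. Replace $y$ by $\frac1q\sum_{k<q}\varrho^{-k}g_\lambda^k(y)$, and put $E=F_\lambda(y)-y$. In the new coordinate, $g_\lambda(y)\equiv\varrho y$ modulo $E$. Since $g_\lambda$ commutes with $F_\lambda$, it preserves the ideal $(E)$. So does the rotation $R(y)=\varrho y$.

For a form $\theta=v\,dy/E$ with $v$ holomorphic, put $\mathcal S\theta=\int_y^{F_\lambda(y)}\theta$. For $0\le t\le1$, the quotient $E(y+tE)/E(y)$ is holomorphic and equals $1$ at the origin. Hence $\mathcal S\theta$ is holomorphic, and for $k\ge0$,
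\[
\mathcal S(E^k\theta)\equiv A_kvE^k\pmod{E^{k+1}},\qquad A_k=\int_0^1\Bigl(\frac{E(y+tE)}{E(y)}\Bigr)^{k-1}dt .
\]
Each $A_k$ is a unit. Solving successively for $k=0,1,2$, we find $\omega=v\,dy/E$ with $v(0)=1$ and $\mathcal S\omega\equiv1$ modulo $E^3$. The case $k=0$ also shows that $\theta$ is holomorphic whenever $\mathcal S\theta\equiv0$ modulo $E$.

We have $\mathcal S(g_\lambda^*\omega)=(\mathcal S\omega)\circ g_\lambda\equiv1$ modulo $E$. So $g_\lambda^*\omega-\omega$ is holomorphic. The map $\phi=R^{-1}\circ g_\lambda$ is the identity modulo $E$. As above, $\int_y^{\phi(y)}\theta$ is holomorphic, and so is its differential $\phi^*\theta-\theta$. Taking $\theta=R^*\omega$, we conclude that $R^*\omega-\omega$ is holomorphic.

Let $a(\lambda)$ be $1/d$ times the sum of the residues of $\omega$ near $0$. Let $\eta$ be the average of $\omega-a\,dE/E$ under the powers of $R$. Then $\eta$ is $R$-invariant and differs from $\omega-a\,dE/E$ by a holomorphic form. Its residues sum to zero, and it is a unit times $dy/E$.

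On a fixed small annulus surrounding the zeros of $E$, the form $\eta$ has a primitive $\Phi$ whose Laurent series has no constant term. Write $\Phi=-x^{d-1}/(d-1)$, with $x$ close to $1/y$. Then $x$ is univalent on the annulus, holomorphic in $\lambda$, and satisfies $x\circ R=\varrho^{-1}x$. Glue the $y$-disk to a disk about $x=0$ along this annulus. We obtain a holomorphic family of spheres, on which $\eta$ extends as $-x^{d-2}dx$. Such a family is locally trivial \cite{FG}. So it has a global coordinate $z$, holomorphic in $\lambda$, with $zx\to1$ as $x\to0$.

In this coordinate, $\eta$ has $d$ poles and no zeros in $\C$, and $\eta\sim dz/z^d$ at $\infty$. Therefore $\eta=dz/P_\lambda$ with $P_\lambda$ monic of degree $d$. We translate $z$ to make it centered. The rotation $R$ extends to the sphere, preserves $\eta$, and becomes $z\mapsto\varrho z$. So the vector field lies in $\Xi_{d,q}$. For $\lambda=0$ we have $z=1/x=y+O(y^2)$, $P_0=z^d$, and $g_0(z)=\varrho z+O(z^d)$.

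Since $E/P_\lambda$ is a unit, $\omega=dz/P_\lambda+a\,dP_\lambda/P_\lambda+db$ with $b$ holomorphic. This gives \eqref{normal}. Passing between segments in $y$ and in $z$ does not change the integral: for small $U$, both lie in the disk of radius $2|P_\lambda(z)|$ about $z$, where $P_\lambda$ has no zero.

Finally, write $F_\lambda(z)-z=u_\lambda P_\lambda$, with $u_\lambda$ a unit. At $\lambda=0$, equation \eqref{normal} gives $u_0=1+O(z^{d-1})$. Differentiating in $\lambda$, and writing $\dot z$ for the variation of the coordinate, we get
\[
\dot F+\dot z\circ F_0-\dot z=u_0\dot P+\dot uz^d+(u_0z^d)'\dot z .
\]
Modulo $z^{d-1}$, this reads $\dot F\equiv\dot P$.
\end{proof}

After shrinking $U$, we may assume that each segment $[z,F_\lambda(z)]$ with $P_\lambda(z)\ne0$ has flat length at most $2$.

\subsection{Orbits Follow Separatrices}
The stability arguments in \cite{BT} and in the appendix by Dias and Tan Lei to \cite{Di} use a free sector around the separatrix. Rib\'on \cite{Ri} tracks long orbits in one-parameter unfoldings. Here we need only a free rectangle of fixed height, and the constants are uniform in any number of parameters.

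Suppose that $\mathcal R(L,h)$ is free for $s$, with $2h<L\le\infty$ and $h\le\sigma/10$. Write $\Psi=\Psi_s$ and $\rho(t)=r(\Psi(t))$ for $h\le t\le L-h$. The function $\rho$ is $1$-Lipschitz, and $h\le\rho(t)\le t$. No geodesic from $\Psi(t)$ reaches $\infty$ before length $\rho(t)$. Hence $\Psi$ extends to
\[
\Omega=\bigcup_{h\le t\le L-h}\{|w-t|<\rho(t)/2\}.
\]
The extension is single-valued and $\Omega$ is simply connected, because the disks are centered on a real interval.

\begin{theorem}\label{tracking}
There are $K$ and $h_0$ such that the following holds for all $\lambda$ near $0$. Let $s$, $L$ and $h$ be as above, with $h\ge h_0$, and let $|w_0-h|<h/8$. For every integer $n$ with $0\le n\le L-2h$, put $r_n=\rho(h+n)$. Then $F_\lambda^n(\Psi(w_0))=\Psi(w_n)\in U$, where
\[
|w_n-(h+n)|<r_n/4\qquad\text{and}\qquad|w_n-w_0-n|\le Kr_n/h .
\]
\end{theorem}

The error may grow while the orbit is far from $\infty$. It is bounded again whenever the orbit returns to distance comparable to $h$, however much time has passed.

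\begin{proof}
Write $P=P_\lambda$. On $\Psi(\Omega)$ we have $r\ge h/2$. By \eqref{small}, $\Psi(\Omega)$ lies well inside $U$ when $h_0$ is large, and
\begin{equation}\label{logder}
|(\log P\circ\Psi)'|=|P'\circ\Psi|\le K/h\quad\text{on }\Omega .
\end{equation}
Let $\Gamma=G\circ\Psi-G(\Psi(h))$, using a holomorphic branch on $\Omega$. We first prove two estimates.

\emph{The drift.} We claim that
\begin{equation}\label{drift}
|\Gamma(w)|\le K\rho(t)/h\qquad\text{for }|w-t|<\rho(t)/2 .
\end{equation}
The function $b$ is bounded and $\rho(t)\ge h$. By \eqref{logder}, it therefore suffices to bound the integral of $dP/P$ along the simple arc $\ell=\Psi([h,t])$.

Take a shortest geodesic from $\Psi(t)$ to $\infty$, and stop it at the circle $\{r=h\}$. This gives a simple arc $\beta$ of length $\rho(t)-h$. Both $\ell$ and $\beta$ lie in $\{r\ge h\}$. Close them up by an arc of the circle $\{r=h\}$, pushed slightly into $\{r<h\}$. By \eqref{small}, the integrals of $dP/P$ along $\beta$ and along the closing arc are bounded by $K\rho(t)/h$ and by $K$.

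If $\beta$ is horizontal, it either retraces $\ell$ or continues along $s$. The closed curve is then trivial or simple. Otherwise $\beta$ crosses $\ell$ transversally. Near a crossing $\Psi(t')$, it has the form $\Psi(t'+xe^{\ii\theta})$ with $e^{\ii\theta}\notin\R$. By Lemma \ref{inj}, it does not meet $\ell$ again for $0<|x|<h/2$. So the closed curve has at most $2\rho(t)/h+1$ double points.

A closed curve with $k$ double points decomposes into at most $k+1$ simple loops. Its winding number about each zero of $P$ is therefore at most $k+1$ in absolute value. By the argument principle, the integral of $dP/P$ around our curve is bounded by $K\rho(t)/h$. This proves \eqref{drift}.

\emph{The sum of the errors.} We claim that
\begin{equation}\label{sum}
\sum_{0\le n\le L-2h}r_n^{-3}\le K/h^2 .
\end{equation}
Consider the rectangles $\{|\Re w-h-n|<1/2,\ |\Im w|<h/2\}$. By Lemma \ref{inj}, their images are disjoint, and each has flat area $h$. On the $n$-th image, $r\le2r_n$. The set $\{r\le x\}$ is covered by the geodesics of length at most $x$ issuing from $\infty$, so its area is at most $\pi(d-1)x^2$. Hence at most $4\pi(d-1)x^2/h$ indices $n$ satisfy $r_n\le x$. Since all $r_n\ge h$, summing over the ranges $2^kh\le r_n<2^{k+1}h$ gives \eqref{sum}.

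\emph{The induction.} Suppose that $w_0,\dots,w_n$ have been found, with $|w_k-(h+k)|<r_k/4$, and that $n+1\le L-2h$. Since $\Psi$ is bounded on $\Omega$, Cauchy's estimate gives
\[
|P(\Psi(w_k))|=|\Psi'(w_k)|\le K/r_k .
\]
The segment from $\Psi(w_n)$ to its image under $F_\lambda$ has flat length at most $2$. For large $h_0$, it lifts to a path from $w_n$ to a point $w_{n+1}$, inside the disk $|w-(h+n+1)|<r_{n+1}/2$. Adding the equations \eqref{normal} for the first $n+1$ steps, we obtain
\[
w_{n+1}+\Gamma(w_{n+1})=w_0+\Gamma(w_0)+n+1+O\Bigl(\sum_{k\le n}r_k^{-3}\Bigr).
\]
We have $r_0=h\le r_{n+1}$. So \eqref{drift} and \eqref{sum} give $|w_{n+1}-w_0-n-1|\le Kr_{n+1}/h$, with $K$ independent of $n$ and $h$. If $h_0>8K$, it follows that
\[
|w_{n+1}-(h+n+1)|<h/8+r_{n+1}/8\le r_{n+1}/4 .
\]
This completes the induction.
\end{proof}

\end{document}
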